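\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\title{Cutoff for the zero-range process with unit rate on tori and cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimension $d\ge 2$, at any fixed positive density, the
zero-range process with unit rate exhibits cutoff on the discrete torus
and on the discrete cube, and we compute its mixing time.
\end{abstract}

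\maketitle

\section{Introduction}

In the zero-range process with unit rate, each occupied vertex of a
graph sends one particle to a random neighbour at rate one, however many
particles it holds. The order of its relaxation time on the discrete
torus was found by Morris \cite{mor}. Much less is known about its
mixing time.

Cutoff, the abrupt fall of the total variation distance from one to
zero, has been understood in two geometries. In dimension one the
process records the gaps of a symmetric exclusion process, and cutoff
for the latter is due to Lacoin \cite{lac1,lac2}. On the complete graph
it was proved by Merle and Salez \cite{ms}, and extended to bounded
monotone rates by Hermon and Salez \cite{hs2}.

The case of lattices and tori in dimension $d\ge2$ is Problem 2.6 in the
lecture notes of Salez \cite{sal}. Its companion for the exclusion
process has recently been solved on tori \cite{hks,chen}. There, the
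mean density solves a linear equation and no site holds more than one
particle. Both properties are lost for the zero-range process, and to
our knowledge the problem has remained open.

In this article we solve it at every fixed positive density. On a graph
of side $n$, the mixing time is the sum of two terms. The first is the
time needed to dissolve a pile which contains all the particles. It has
order $n^d$ for $d\ge3$ and $n^2\log n$ for $d=2$. The second is the
time needed for the slowest Fourier mode to sink to the level of the
equilibrium fluctuations, and has order $n^2\log n$. In dimension two
both terms contribute to the leading constant.

The main difficulty is that piles rule out a logarithmic Sobolev
inequality on the diffusive scale, whereas in dimension two we need such
an inequality with its exact constant. We show that it holds for
functions supported on flat configurations, and that leaving this set
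costs a definite amount of Dirichlet form.

The tool comes from the work of Jara and Menezes \cite{jm} and of Jara
and Landim \cite{jl} on nonequilibrium fluctuations. They compare the
occupation of a site with an average over a large set by integrating by
parts along a flow. The error is paid with the Dirichlet form, at a price
given by the energy of the flow, which is of order $\log n$ for $d=2$ and
of order $1$ for $d\ge3$. This yields entropy bounds and a
Boltzmann--Gibbs principle. Here we let the flow depend on the
configuration. A flow issued from the least typical block detects the
piles, and a flow driven by the density fluctuations gives the
Boltzmann--Gibbs principle behind the lower bound. The least energy of a
flow from a point to the whole graph appears in the mixing time itself.

Other ideas are borrowed as well. Entropy production estimates were
applied to cutoff in \cite{gjmm}. The picture of a solid phase dissolving
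into a liquid is that of \cite{ms}, and the reduction of the Dirichlet
form to a single particle is used in \cite{hs1}. We also rely on the
$H_{-1}$ method \cite{cy}, the two-scale decomposition of the entropy
\cite{ly,govw}, the spectral profile \cite{gmt}, and the use of the
slowest mode as a distinguishing statistic \cite{wil}.

\section{Notation and results}

Fix $d\ge2$. Let $\Lambda_n=\{0,\dots,n-1\}^d$ and $N=n^d$. We give
$\Lambda_n$ its nearest-neighbour bonds, with either periodic boundary
conditions (the \emph{torus}) or free ones (the \emph{cube}). Set
$p(x,y)=1/(2d)$ if $x$ and $y$ are neighbours, $p(x,y)=0$ otherwise, and
\[
(\Delta F)(x)=\sum_y p(x,y)\,[F(y)-F(x)]\,.
\]
The spectral gap $\gamma_n$ of $-\Delta$ equals
$d^{-1}[1-\cos(2\pi/n)]$ on the torus and $d^{-1}[1-\cos(\pi/n)]$ on the
cube. Let $\delta_y$ be the indicator of the site $y$. The Green function
$G$ is defined by $-\Delta G(\cdot,y)=\delta_y-1/N$ and
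$\sum_xG(x,y)=0$. We write $G_n=G(0,0)$.

Let $\Omega_m$ be the set of $\eta\in\{0,1,2,\dots\}^{\Lambda_n}$ with
$\sum_x\eta_x=m$, and let $g(k)=\mathbf 1\{k\ge1\}$. The zero-range
process with unit rate is the Markov chain $\eta(t)$ on $\Omega_m$
generated by
\[
(Lf)(\eta)=\sum_{x,y}p(x,y)\,g(\eta_x)\,
[f(\eta-\delta_x+\delta_y)-f(\eta)]\,.
\]
It is reversible for the uniform measure $\pi$ on $\Omega_m$. Throughout,
$m$ depends on $n$ and the density $\rho=m/N$ converges to a limit in
$(0,\infty)$.

\subsection{The mixing time}

Let $d_n(t)=\max_\eta\|\bb P_\eta[\eta(t)\in\cdot\,]-\pi\|_{\rm TV}$, and
set
\[
\lambda=\frac{\gamma_n}{(1+\rho)^2}\,,\qquad
t_1=\Big(\rho+\frac{\rho^2}2\Big)NG_n\,,\qquad
t_2=\frac{\log N}{2\lambda}\,\cdot
\]

\begin{theorem}\label{t1}
On the torus and on the cube, for every $d\ge2$ and $0<\alpha<1$,
\[
\lim_{n\to\infty}d_n\big((1-\alpha)(t_1+t_2)\big)=1\,,\qquad
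\lim_{n\to\infty}d_n\big((1+\alpha)(t_1+t_2)\big)=0\,.
\]
\end{theorem}

\begin{remark}\label{r1}
Let $\mc G(z)$ be the expected number of visits to $z$ of the simple
random walk on $\bb Z^d$ started at the origin. On the torus,
\[
t_1+t_2\sim
\begin{cases}
\Big\{\dfrac{\rho(2+\rho)}{\pi}+\dfrac{(1+\rho)^2}{\pi^2}\Big\}\,n^2\log n
& \text{if } d=2\,,\\[8pt]
\mc G(0)\,\big(\rho+\rho^2/2\big)\,n^d & \text{if } d\ge3\,.
\end{cases}
\]
On the cube, the first line is multiplied by $4$, and in the second one
$\mc G(0)$ is replaced by $\sum_{z\in\{0,1\}^d}\mc G(z)$. The factor
$\rho+\rho^2/2$ is the one found on the complete graph in \cite{ms}.
\end{remark}

\begin{remark}
The lower bound is attained when all the particles start at the origin.
We do not determine the cutoff window, and we do not treat densities
which tend to $0$ or to $\infty$.
\end{remark}

\subsection{The hydrodynamic estimate}

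For functions on $\Lambda_n$, let $\<F,F'\>=\sum_xF(x)F'(x)$, let $|F|_q$
be the $\ell^q$ norm, and let $\bar F=N^{-1}\sum_xF(x)$. Define the
seminorms
\[
\|F\|_1^2=\<F,-\Delta F\>\,,\qquad
\|F\|_{-1}^2=\sum_{x,y}G(x,y)F(x)F(y)\,.
\]
Both vanish on constants. Let $\Phi(r)=r/(1+r)$, and consider the system
of ordinary differential equations
\begin{equation}\label{pde}
\partial_tu_t=\Delta\Phi(u_t)\,.
\end{equation}
It preserves nonnegativity and the total mass, and it satisfies the
maximum principle.

\begin{theorem}\label{t2}
For every $A<\infty$ there exists a finite constant $C_A$ such that, for
all large $n$, all $\eta\in\Omega_m$ and all $t\le ANG_n$, the solution of
\eqref{pde} with $u_0=\eta$ satisfies
\[
\bb E_\eta\big[\,\|\eta(t)-u_t\|_{-1}^2\,\big]\le C_A\,N^2G_n\,n^{-1/4}\,.
\]
\end{theorem}

\subsection{The entropy estimate}

A \emph{density} is a function $f\ge0$ on $\Omega_m$ with
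$\int f\,d\pi=1$. We write $E_f$ for the expectation under $f\,d\pi$, and
\[
H(f)=\int f\log f\,d\pi\,,\qquad I(f)=-\int\sqrt f\,L\sqrt f\,d\pi\,.
\]

\begin{theorem}\label{t3}
For every $\eps>0$ there exists $c_0>0$ such that, for all large $n$,
all $h\ge0$ and all densities $f$ with $\pi[f>0]\le e^{-h}$,
\[
I(f)\ge\min\Big\{(1-\eps)\,\frac\lambda2\,(h-2)\,,\ \frac{c_0}{G_n}\Big\}\,.
\]
\end{theorem}

Below, $c$ and $C$ are positive constants which depend only on $d$ and on
the limit of $\rho$. Statements are meant for large $n$, once the
parameters $\eps$, $\delta$, $\alpha$ have been fixed, and the terms
$o(1)$ are uniform in the initial condition.

Section \ref{s3} outlines the argument and presents the integration by
parts. Theorems \ref{t2} and \ref{t3} are proved in Sections \ref{s4} and
\ref{s5}, and the Boltzmann--Gibbs principle in Section \ref{s6}. Theorem
\ref{t1} is deduced in Section \ref{s7}. Sections \ref{s8} and \ref{s9}
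contain auxiliary results, whose proofs do not use the rest of the
article.

\section{Sketch of the proof of Theorem \ref{t1}}\label{s3}

Let $f_t$ be the density of the law of $\eta(t)$. Since
$(d/dt)H(f_t)\le-4I(f_t)$ and $|\Omega_m|\le2^{N+m}$,
\begin{equation}\label{ent}
\int_s^\infty I(f_t)\,dt\le H(f_s)\le CN\,.
\end{equation}

For the upper bound we follow the entropy through two stages. Every
solution of \eqref{pde} has lost its piles by time $t_1$. Theorem
\ref{t2} transfers this fact to the particles, and the entropy is $o(N)$
shortly afterwards. Theorem \ref{t3} then brings it down to a constant
in a further time $t_2+o(t_1+t_2)$.

For the lower bound we start from a single pile, which survives until
time $(1-o(1))t_1$. This is enough for $d\ge3$. For $d=2$, the pile
leaves behind a slowest mode of size $N^{1-o(1)}$. We follow this mode
first with Theorem \ref{t2}, and then with the Boltzmann--Gibbs
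principle, until it is almost as small as $\sqrt N$.

\subsection*{Flows}

If $F$ has sum zero, then $|\<F,F'\>|\le\|F\|_{-1}\|F'\|_1$. This is the
summation by parts along a flow of least energy with divergence $F$. By
Lemma \ref{green}, $n^2=o(NG_n)$, $G_n\le C\log n$, and
\begin{equation}\label{sob}
\|\delta_x\|_{-1}^2\le G_n\,,\qquad
|F(x)-\bar F|^2\le G_n\|F\|_1^2\,,\qquad
\gamma_n\|F\|_{-1}^2\le|F|_2^2\,.
\end{equation}

Let $V=\lfloor n^{1/4}\rfloor$. Cut each line of $\Lambda_n$ parallel to
the first axis into intervals of $V$ or $V+1$ sites, called
\emph{blocks}. There are $M\le N/V$ of them. For a block $B$, let
\[
k_B=\sum_{x\in B}\eta_x\,,\qquad \Phi_B=\frac{k_B}{|B|+k_B-1}\,,
\qquad\text{so that}\quad 0\le\Phi_B-\Phi\Big(\frac{k_B}{|B|}\Big)\le\frac1V\,\cdot
\]
Denote by $\|F\|_{1,B}^2$ and $I_B(f)$ the contributions of the bonds
inside $B$ to $\|F\|_1^2$ and $I(f)$. Writing $\osc_AF=\max_AF-\min_AF$,
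we have
\begin{equation}\label{osc}
(\osc_BF)^2\le2dV\|F\|_{1,B}^2\,,\qquad
(\osc_{\Lambda_n}F)^2\le4G_n\|F\|_1^2\,.
\end{equation}

\subsection*{Integration by parts}

Let $\hat\pi$ be the measure which gives mass $1/|\Omega_m|$ to each
$\zeta\in\Omega_{m-1}$. Given a density $f$, set
$U_\zeta(x)=\sqrt{f(\zeta+\delta_x)}$. The change of variables
$\eta=\zeta+\delta_x$ gives
\begin{equation}\label{dir}
I(f)=\int\|U_\zeta\|_1^2\,d\hat\pi\,,\qquad
I_B(f)=\int\|U_\zeta\|_{1,B}^2\,d\hat\pi\,,
\end{equation}
and, for any family of functions $a_\zeta$ on $\Lambda_n$,
\begin{equation}\label{add}
\int\<a_\zeta,U_\zeta^2\>\,d\hat\pi
=E_f\Big[\sum_xg(\eta_x)\,a_{\eta-\delta_x}(x)\Big]\,.
\end{equation}
In particular, a factor $1+\zeta_x$ in $a_\zeta(x)$ turns $g(\eta_x)$ into
$\eta_x$. The next lemma is our version of the flow estimate of
\cite{jm,jl}.

\begin{lemma}\label{ibp}
{\rm(a)} Let $a_\zeta,b_\zeta\ge0$ be supported in $A\subset\Lambda_n$,
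with $|a_\zeta|_1=|b_\zeta|_1\le1$. Then
\[
\Big(\int\<a_\zeta-b_\zeta,U_\zeta^2\>\,d\hat\pi\Big)^2
\le2\int(\osc_AU_\zeta)^2\,d\hat\pi\,\int\<a_\zeta+b_\zeta,U_\zeta^2\>\,d\hat\pi\,.
\]
{\rm(b)} If $\sigma_\zeta$ has sum zero and $|\sigma_\zeta|_1\le K$, then
\[
\Big|\int\<\sigma_\zeta,U_\zeta^2\>\,d\hat\pi\Big|
\le2\Big(I(f)\int\|\sigma_\zeta\|_{-1}^2\,\overline{U_\zeta^2}\,d\hat\pi\Big)^{1/2}
+KG_nI(f)\,.
\]
\end{lemma}

\begin{proof}
Omit $\zeta$ from the notation. If $a\ne0$, then $\<a-b,U^2\>$ equals
\[
|a|_1^{-1}\sum_{x,y}a(x)b(y)\,[U(x)-U(y)]\,[U(x)+U(y)]\,.
\]
Its absolute value is at most
$(\osc_AU)\<a+b,U\>\le(\osc_AU)\{2\<a+b,U^2\>\}^{1/2}$, and (a) follows
from the Schwarz inequality. For (b), write
\[
\<\sigma,U^2\>=2\bar U\<\sigma,U\>+\<\sigma,(U-\bar U)^2\>\,.
\]
In absolute value, the first term is at most
$2\bar U\|\sigma\|_{-1}\|U\|_1$. By \eqref{sob}, the second is at most
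$KG_n\|U\|_1^2$. Integrate and use \eqref{dir}.
\end{proof}

Let $w^B_\zeta$ be the probability vector
$(1+\zeta)\mathbf 1_B/(|B|+k_B(\zeta))$.

\begin{corollary}\label{one}
For every density $f$,
\[
\sum_B\Big|E_f\Big[\sum_{x\in B}g(\eta_x)-|B|\Phi_B\Big]\Big|
\le CV\sqrt{NI(f)}\,.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{ibp}(a) with $a_\zeta=\mathbf 1_B/|B|$ and
$b_\zeta=w^B_\zeta$. By \eqref{add} and \eqref{osc}, the term of index $B$
is at most $CV^{3/2}I_B(f)^{1/2}$. Sum over $B$ with the Schwarz
inequality.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

For a nonnegative solution $u_t$ of \eqref{pde} with mass $m$, set
$v_t=1+u_t$ and $\phi_t=\Phi(u_t)=1-1/v_t$. Then
\begin{equation}\label{logv}
\frac d{dt}\sum_x\log v_t(x)=\|\phi_t\|_1^2\,,\qquad
0\le\sum_x\log v_t(x)\le N\log(1+\rho)\,.
\end{equation}

Write $g(\eta)$ for the function $x\mapsto g(\eta_x)$, so that
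$L\eta=\Delta g(\eta)$. Let $D(x)=G(x,x)$. The definition of $G$ gives
\[
\sum_yp(x,y)\|\delta_y-\delta_x\|_{-1}^2=\Delta D(x)+2(1-1/N)\,.
\]
Hence, for every function $u$ of mass $m$,
\begin{equation}\label{gen}
L\big\{\|\eta-u\|_{-1}^2-\<D,\eta\>\big\}
\le2\sum_x\big[\,1-(\eta_x-u(x))\,\big]\,g(\eta_x)\,.
\end{equation}
Note that $0\le\<D,\eta\>\le mG_n$.

\begin{proof}[Proof of Theorem \ref{t2}]
Let $Q_t(\eta)=\|\eta-u_t\|_{-1}^2-\<D,\eta\>$, so that
$\partial_tQ_t=2\<\eta-u_t,\phi_t\>$. We combine this with \eqref{gen} and
the identities $\eta_xg(\eta_x)=\eta_x$ and $u\Phi(u)=v-2+1/v$, and obtain
\[
\frac12(\partial_t+L)Q_t\le\sum_x
\Big\{2-v_t(x)\,[1-g(\eta_x)]-\frac{1+\eta_x}{v_t(x)}\Big\}\,.
\]
Fix a block $B$, and let $v_-$, $v_+$ be the minimum and the maximum of
$v_t$ on $B$. These numbers are not random. The blocks with $v_->V$
contain at most $(N+m)/V$ sites in all, and each site contributes at most
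$2$.

If $v_-\le V$, the sum over $B$ is at most
\[
2|B|-v_-\sum_{x\in B}[1-g(\eta_x)]-\frac{|B|+k_B}{v_+}\,\cdot
\]
Replace $\sum_{x\in B}g(\eta_x)$ by $|B|\Phi_B$. By Corollary \ref{one},
the total cost in expectation is at most $CV^2\sqrt{NI(f_t)}$. Since
$1-\Phi_B\ge(|B|-1)/(|B|+k_B)$, the inequality between the arithmetic and
geometric means bounds the resulting expression by
\[
2|B|-2\sqrt{|B|(|B|-1)\,v_-/v_+}
\le2+2|B|\Big(1-\frac{v_-}{v_+}\Big)\le2+2|B|\,V\osc_B\phi_t\,.
\]
Summing over the blocks and using \eqref{osc},
\[
\frac d{dt}\bb E_\eta[Q_t(\eta(t))]
\le\frac{CN}V+CV^2\sqrt N\,\big\{\|\phi_t\|_1+I(f_t)^{1/2}\big\}\,.
\]
By \eqref{ent}, \eqref{logv} and the Schwarz inequality,
\[
\bb E_\eta\|\eta(t)-u_t\|_{-1}^2\le mG_n+CNt/V+CV^2N\sqrt t\,.
\]
As $NG_n\ge n^2\ge V^8$, the theorem follows.
\end{proof}

We turn to the behaviour of \eqref{pde}. Since $u\Phi(u)=u-\Phi(u)$,
\begin{equation}\label{hm1}
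\frac d{dt}\|u_t\|_{-1}^2=-2\<u_t-\rho,\phi_t\>
=-2N(1+\rho)\,[\Phi(\rho)-\bar\phi_t]\,.
\end{equation}
This is nonpositive, because $\Phi$ is concave.

\begin{lemma}\label{melt}
Uniformly over nonnegative initial data of mass $m$,
$\|u_{t_1}\|_{-1}^2=o(N^2G_n)$. Moreover, for each $\eps>0$,
$|u_t-\rho|_\infty=o(1)$ uniformly in $t\ge t_1+2\eps NG_n$.
\end{lemma}

\begin{proof}
Let $r(t)=\|u_t\|_{-1}/(N\sqrt{G_n})$, which is at most $\rho$. Set
$K=(NG_n/n^2)^{1/2}$, so that $K\to\infty$, and let
$z=N^{-1}\sum_x(u_t(x)-K)_+$. Apply the first bound of \eqref{sob} to
$(u_t-K)_+$ and the third one to $u_t\wedge K$. This gives
$r\le z+o(1)$. By concavity, $\bar\phi_t\le\Phi(\rho-z)+1/K$. Thus
\eqref{hm1} yields
\[
NG_n\,r\,r'\le-\frac z{1+\rho-z}+o(1)\le-\frac r{1+\rho-r}+o(1)\,.
\]
Suppose that $r(t_1)\ge\delta$ for some fixed $\delta>0$. Then on
$[0,t_1]$ the derivative of $(1+\rho)r-r^2/2$ is at most
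$-(1-o(1))/(NG_n)$. This function starts below $\rho+\rho^2/2$, so it is
$o(1)$ at time $t_1$. It is also at least $r$, a contradiction. This proves
the first claim.

By the first claim and \eqref{hm1}, there is a time
$s\in[t_1,t_1+\eps NG_n]$ at which $\bar\phi_s=\Phi(\rho)-o(1)$. By
Jensen's inequality,
\[
N^{-1}\sum_x\log v_s(x)\ge-\log(1-\bar\phi_s)=\log(1+\rho)-o(1)\,.
\]
By \eqref{logv}, there is then a time $s'\le s+\eps NG_n$ at which
$G_n\|\phi_{s'}\|_1^2=o(1)$. By \eqref{sob}, $\phi_{s'}$ is uniformly close
to its average, which is at most $\Phi(\rho)<1$. Hence $u_{s'}$ is
uniformly close to a constant, necessarily $\rho$. The maximum principle
extends this to later times.
\end{proof}

\begin{lemma}\label{pile}
Let $u_0=m\delta_0$, let $\eps>0$ be small, and let $t=t_1-\eps NG_n$. Then
$u_t(0)\ge c\,\eps N$, and $u_t(x)\le CG_n$ for $x\ne0$.
\end{lemma}

\begin{proof}
Let $\omega(x)=1-G(0,x)/G_n$ and $\omega_*=\max\omega$. By Lemma
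\ref{green}, $\omega_*=1+o(1)$, and $\omega(x)\ge1/(2G_n)$ for $x\ne0$.
Moreover $\omega(0)=0$, and $-\Delta\omega=1/(NG_n)$ away from the origin.
Set
\[
b(s)^2=\omega_*^2+2\omega_*s/(NG_n)\,.
\]
On $\Lambda_n\setminus\{0\}$, the function $b(s)/\omega(x)$ is a
supersolution of the cooperative system $\partial_sv=-\Delta(1/v)$, with
boundary value $1/v(0)=0$. It dominates $v_0=1$. Hence
$v_s(x)\le b(s)/\omega(x)$ for $x\ne0$, which gives the second claim.

Next, $1/\omega=1+(1-\omega)+(1-\omega)^2/\omega$, so that by Lemma
\ref{green}
\[
\sum_{x\ne0}\frac1{\omega(x)}\le N+\frac2{G_n}\sum_xG(0,x)^2=(1+o(1))N\,.
\]
Since $b(t)^2=(1+\rho)^2-2\eps+o(1)$ and $\sum_xv_t(x)=(1+\rho)N$, the
first claim follows.
\end{proof}

Let $\psi(x)=\cos(2\pi x_1/n)$ on the torus and
$\psi(x)=\cos(\pi(x_1+\frac12)/n)$ on the cube. Then
$\Delta\psi=-\gamma_n\psi$, and $\psi$ sums to zero on each line parallel
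to the first axis.

\begin{lemma}\label{mode}
Let $d=2$ and $u_0=m\delta_0$. There is a constant $C_1$ such that, for all
small $\eps>0$ and all $t_1\le t\le t_1+t_2$,
\[
\<\psi,u_t\>\ge N^{1-C_1\eps}e^{-\lambda(t-t_1)}\,,\qquad
\|u_t\|_{-1}\le N^{1+C_1\eps}e^{-\lambda(t-t_1)}\,.
\]
\end{lemma}

\begin{proof}
Call a function \emph{decreasing} if, on each line parallel to the first
axis, it is a nonincreasing function of the graph distance from $x_1$ to
$0$. The function $\psi$ is decreasing. By Chebyshev's sum inequality,
$\<\psi,F\>\ge0$ whenever $F$ is decreasing.

We claim that $u_t$ is decreasing. Let $w(x)=u_t(x)-u_t(x+e_1)$, for
$0\le x_1\le n-2$ on the cube and $0\le x_1\le\lfloor n/2\rfloor-1$ on the
torus, where $u_t$ is even in $x_1$. We have
$\phi_t(x)-\phi_t(x+e_1)=a(x)w(x)$ with $0\le a\le1$. Thus $w$ solves a
linear system with nonnegative off-diagonal coefficients, and it remains
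nonnegative.

The function $u_t-[u_t(0)-u_t(e_1)]\delta_0$ is also decreasing. By Lemma
\ref{pile}, $\<\psi,u_t\>\ge c\,\eps N$ at time $t_1-\eps NG_n$. If
$\beta\ge\max_x\Phi'(u_t(x))$, then $\beta u_t-\phi_t$ is decreasing, and
therefore
\[
\frac d{dt}\<\psi,u_t\>=-\gamma_n\<\psi,\phi_t\>\ge-\beta\gamma_n\<\psi,u_t\>\,.
\]
We may always take $\beta=1$. After time $t_1+2\eps NG_n$, Lemma
\ref{melt} allows us to take $\beta=(1+\rho)^{-2}+o(1)$. In dimension two,
$\gamma_nNG_n$ and $\gamma_nt_2$ are at most $C\log N$, and the first bound
follows.

For the second one, $\|u_t\|_{-1}\le m\sqrt{G_n}$ at all times. After time
$t_1+2\eps NG_n$, by \eqref{hm1}, Lemma \ref{melt} and \eqref{sob},
\[
\frac d{dt}\|u_t\|_{-1}^2=-2\<u_t-\rho,\phi_t-\Phi(\rho)\>
\le-2(1-o(1))\,\lambda\,\|u_t\|_{-1}^2\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s5}

Fix a small $\delta>0$. A configuration is \emph{flat} if
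$|k_B-\rho|B||\le\delta V$ for every block $B$. We first bound the
probability of not being flat, and then prove a logarithmic Sobolev
inequality for densities supported on flat configurations.

\subsection*{Atypical blocks}

Let $\beta=V^{-1/2}$ and
\[
Z_{B,\pm}=e^{\pm\beta(k_B-\rho|B|)}\,,\qquad
Z=\sum_B(Z_{B,+}+Z_{B,-})\,,\qquad S=\beta^{-1}\log Z\,.
\]
Configurations with $S\le\delta V$ are flat.

\begin{lemma}\label{bad}
For every density $f$,
\[
E_f[\mathbf 1\{S\ge\delta V/2\}]\le C\delta^{-2}G_nI(f)+N^{-5}\,.
\]
\end{lemma}

\begin{proof}
Let $F_{B,\pm}=Z_{B,\pm}/(e^{\beta\delta V/2}+Z)$ and
$F=\sum_{B,\pm}F_{B,\pm}$. Then $F\le1$, and $F\ge1/2$ on
$\{S\ge\delta V/2\}$. These formulas make sense for any number of
particles. The removal of a particle multiplies each $F_{B,\pm}$ by a
factor $1+O(\beta)$.

Let $w_\zeta=(1+\zeta)/(N+m-1)$, a probability vector, and set
\begin{align*}
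a_\zeta&=\sum_B\big\{F_{B,+}(\zeta)\,w^B_\zeta+F_{B,-}(\zeta)\,w_\zeta\big\}\,,\\
b_\zeta&=\sum_B\big\{F_{B,+}(\zeta)\,w_\zeta+F_{B,-}(\zeta)\,w^B_\zeta\big\}\,.
\end{align*}
Both have mass $F(\zeta)$. Let $\Phi_*=m/(N+m-1)$. By \eqref{add},
$\int\<a_\zeta+b_\zeta,U^2_\zeta\>\,d\hat\pi\le CE_f[F]$, and
\[
\int\<a_\zeta-b_\zeta,U_\zeta^2\>\,d\hat\pi
=E_f\Big[\sum_{B,\pm}\pm F_{B,\pm}\,(\Phi_B-\Phi_*)\Big]+O(\beta)\,E_f[F]\,.
\]
If $\pm(k_B-\rho|B|)\ge\delta V/4$, then $\pm(\Phi_B-\Phi_*)\ge c\delta$.
Otherwise, $F_{B,\pm}\le e^{-\beta\delta V/4}$. Lemma \ref{ibp}(a) with
$A=\Lambda_n$ and \eqref{osc} now give
\[
(c\delta-C\beta)\,E_f[F]\le C\sqrt{G_nI(f)\,E_f[F]}+CNe^{-\delta\sqrt V/4}\,.
\]
The last term is smaller than any negative power of $N$, and the lemma
follows from Young's inequality.
\end{proof}

\subsection*{Two scales}

Let $\pi^\star$ be the law of the vector $k=(k_B)$ under $\pi$, and let
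$f^\star(k)=E_\pi[f\,|\,k]$. Write
$H(f^\star)=\sum_k\pi^\star(k)f^\star(k)\log f^\star(k)$. Let
$\Ent_B(f)$ be the entropy of $f$ under $\pi$ conditioned on the
configuration outside $B$. Given $k$, the measure $\pi$ is a product over
the blocks. By the chain rule and tensorization,
\begin{equation}\label{two}
H(f)\le H(f^\star)+\sum_B\int\Ent_B(f)\,d\pi\,.
\end{equation}

Encode the configuration in $B$ by a word made of $k_B$ stars and $|B|-1$
bars. The dynamics inside $B$ becomes a symmetric exclusion process on a
segment, whose spectral gap is at least $c(|B|+k_B)^{-2}$ \cite{qua}.
There are at most $2^{|B|+k_B}$ words. For the uniform measure on $K\ge2$
points, $\Ent(f)\le C(\log K)\operatorname{Var}(\sqrt f)$ \cite{dsc}.
Hence, for every $j\ge0$,
\begin{equation}\label{crude}
\int\Ent_B(f)\,\mathbf 1\{k_B\le j\}\,d\pi\le C(V+j)^3I_B(f)\,.
\end{equation}

Let $\Psi(s,s')=s\log(s/s')-s+s'$, with $\Psi(0,0)=0$. This function is
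nonnegative, jointly convex and homogeneous of degree one, and
$\Ent_\mu(f)=\inf_{s>0}\int\Psi(f,s)\,d\mu$ for every probability measure
$\mu$.

\begin{proposition}\label{lsi}
For every density $f$ supported on flat configurations,
\[
H(f)\le(1+C\delta)\,\frac2\lambda\,I(f)+1\,.
\]
\end{proposition}

\begin{proof}
By \eqref{crude}, the last sum in \eqref{two} is at most $CV^3I(f)$, and
$V^3=o(1/\lambda)$. We estimate $H(f^\star)$ in three steps.

\smallskip\noindent\emph{Step 1: a shift of the particle numbers.}
Let $\mc W$ be the set of vectors $k$ of sum $m$ with
$|k_B-\rho|B||\le2\delta V$ for all $B$. Lemma \ref{bad} with $f=1$ gives
$\pi^\star(\mc W)\ge1/2$. Let
$k_+=\lceil\rho(V+1)+2\delta V\rceil$ and $a=\lceil k_+^2/(V-1)\rceil$, and
set
\[
b_B(a+j)=(a+j)!\,\binom{|B|+j-1}{j}\,,\qquad0\le j\le k_+\,.
\]
For $1\le j\le k_+$,
\[
\frac{b_B(a+j)}{b_B(a+j-1)}=a+j+|B|-1+\frac{a(|B|-1)}j\,\cdot
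\]
By the choice of $a$, this ratio is nonincreasing in $j$. We may therefore
extend $b_B$, geometrically on both sides, to a positive log-concave
sequence on $\{0,1,2,\dots\}$.

Let $P$ be the probability measure on integer vectors $k$ of sum $m$, with
entries at least $-a$, which is proportional to
$\prod_Bb_B(a+k_B)/(a+k_B)!$. On $\mc W$ we have $\pi^\star=\theta P$, where
$\theta=\pi^\star(\mc W)/P(\mc W)\ge1/2$. Extend $f^\star$ by zero. Then
$H(f^\star)=\theta\Ent_P(f^\star)-\log\theta$.

Apply Lemma \ref{fact} to the shifted vector $(a+k_B)$. Let $e_B$ be the
coordinate vector of the block $B$. Only those $\kappa$ for which
$f^\star(\kappa+e_B)>0$ for some $B$ contribute, and for them all the
vectors $\kappa+e_{B'}$ belong to $\mc W$. Hence
\begin{equation}\label{st1}
H(f^\star)\le\log2+\sum_\kappa\inf_{s>0}\sum_B(a+\kappa_B+1)\,
\pi^\star(\kappa+e_B)\,\Psi\big(f^\star(\kappa+e_B),s\big)\,,
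\end{equation}
where the sum is over these $\kappa$.

\smallskip\noindent\emph{Step 2: back to the sites.}
Fix such a $\kappa$, and let $\Omega(\kappa)$ be the set of
$\zeta\in\Omega_{m-1}$ with $k(\zeta)=\kappa$. Choose $\zeta$ uniformly in
$\Omega(\kappa)$, and then $x$ according to $w_\zeta^B$. The configuration
$\eta=\zeta+\delta_x$ is uniform among those with $k(\eta)=\kappa+e_B$,
because its weight is proportional to $\sum_{x\in B}\eta_x=\kappa_B+1$.

Let $s_\zeta=\overline{U^2_\zeta}$, and take for $s$ in \eqref{st1} the
average of $s_\zeta$ over $\Omega(\kappa)$. By the joint convexity of
$\Psi$,
\[
\pi^\star(\kappa+e_B)\,\Psi\big(f^\star(\kappa+e_B),s\big)
\le\int_{\Omega(\kappa)}\sum_{x\in B}\frac{1+\zeta_x}{\kappa_B+1}\,
\Psi\big(U_\zeta(x)^2,s_\zeta\big)\,d\hat\pi\,.
\]
The ratios $(a+\kappa_B+1)/(\kappa_B+1)$ and $(|B|+\kappa_B)/|B|$ are both
at most $(1+C\delta)(1+\rho)$. Therefore
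\begin{equation}\label{st2}
H(f^\star)\le\log2+(1+C\delta)(1+\rho)^2\int\sum_B|B|\,
\max_{x\in B}\Psi\big(U_\zeta(x)^2,s_\zeta\big)\,d\hat\pi\,.
\end{equation}

\smallskip\noindent\emph{Step 3: one particle.}
The function $r\mapsto\Psi(r^2,1)^{1/2}$ has derivative of absolute value
$2r|\log r|\,\Psi(r^2,1)^{-1/2}$, which is at most $C\sqrt{\log N}$ on
$[0,\sqrt N]$. Since $U_\zeta^2\le Ns_\zeta$, homogeneity gives, for $x$
and $y$ in $B$,
\[
\Psi\big(U_\zeta(x)^2,s_\zeta\big)\le(1+\delta)\,\Psi\big(U_\zeta(y)^2,s_\zeta\big)
+C\delta^{-1}(\log N)\,(\osc_BU_\zeta)^2\,.
\]
Sum over $y\in B$, and then over $B$. By Lemma \ref{walk} and \eqref{osc},
the integrand in \eqref{st2} is at most
\[
\Big\{(1+2\delta)\,\frac2{\gamma_n}+C\delta^{-1}V^2\log N\Big\}\,\|U_\zeta\|_1^2\,.
\]
As $V^2\log N=o(1/\gamma_n)$, the proposition follows from \eqref{dir}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
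Let $c_0=\delta^3$ and assume that $I(f)\le c_0/G_n$. Let $\chi$ be the
function of $S$ which equals $1$ for $S\le3\delta V/4$, vanishes for
$S\ge\delta V$, and is linear in between. By Lemma \ref{bad},
$E_f[\chi^2]\ge1-C\delta$.

A jump from a block $B$ to a block $B'$ changes $S$ by at most
$C(z_B+z_{B'})$, where $z_B=(Z_{B,+}+Z_{B,-})/Z$. Since $\sum_Bz_B=1$,
\[
\sum_{x,y}p(x,y)\,g(\eta_x)\,[\chi(\eta-\delta_x+\delta_y)-\chi(\eta)]^2
\le\frac{C}{\delta^2V}\,\mathbf 1\{S\ge\delta V/2\}\,.
\]
By Young's inequality, Lemma \ref{bad} and the fact that $G_n=o(V)$,
\[
I(f\chi^2)\le(1+\delta)I(f)+\frac C{\delta^3V}\,E_f[\mathbf 1\{S\ge\delta V/2\}]
\le(1+2\delta)I(f)+N^{-5}\,.
\]
The density $f\chi^2/E_f[\chi^2]$ is supported on flat configurations. Its
support has measure at most $e^{-h}$, so its entropy is at least $h$.
Proposition \ref{lsi} yields $h\le(1+C\delta)(2/\lambda)I(f)+2$. It remains
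to choose $\delta$ small in terms of $\eps$.
\end{proof}

\section{The Boltzmann--Gibbs principle}\label{s6}

Let $Y(\eta)=\<\psi,\eta\>$. Then
\begin{equation}\label{LY}
LY+\lambda Y=-\gamma_n\,\Xi\,,\qquad\text{where}\quad
\Xi(\eta)=\<\psi,g(\eta)\>-\frac{Y(\eta)}{(1+\rho)^2}\,\cdot
\end{equation}

\begin{proposition}\label{bg}
Let $\varphi:\bb R\to[-1,1]$ be $K$-Lipschitz. For every density $f$,
\[
\big|E_f[\varphi(Y)\,\Xi]\big|\le
C\Big\{\sqrt{I(f)\,\big(G_n+E_f\|\eta\|_{-1}^2\big)}+NG_nI(f)+NK+1\Big\}\,.
\]
\end{proposition}

\begin{proof}
The function
\[
\sigma_\zeta=\varphi(Y(\zeta))\,\Big\{\psi\,(\zeta-\rho)
-\frac{Y(\zeta)}{N+m-1}\,(1+\zeta)\Big\}
\]
has sum zero, and $|\sigma_\zeta|_1\le CN$. Write
$\zeta-\rho=(1+\zeta)-(1+\rho)$. By \eqref{add},
$\int\<\sigma_\zeta,U_\zeta^2\>\,d\hat\pi$ is the expectation under $E_f$ of
\[
\sum_x\varphi(Y-\psi(x))\Big\{\psi(x)\eta_x-(1+\rho)\psi(x)g(\eta_x)
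-\frac{(Y-\psi(x))\,\eta_x}{N+m-1}\Big\}\,.
\]
Replacing $\varphi(Y-\psi(x))$ by $\varphi(Y)$ costs at most $CNK$. What
remains is
\[
\varphi(Y)\Big\{\frac{N\,Y}{N+m-1}-(1+\rho)\<\psi,g(\eta)\>\Big\}
=-(1+\rho)\,\varphi(Y)\,\Xi+O(1)\,.
\]

We now bound $\|\sigma_\zeta\|_{-1}$. If $F$ has sum zero, then
\[
\|\psi F\|_1\le\|F\|_1+Cn^{-1}|F|_2\le C\|F\|_1\,.
\]
By duality, $\|\psi(\zeta-\bar\zeta)\|_{-1}\le C\|\zeta\|_{-1}$. Also
$\bar\zeta=\rho-1/N$ and $|Y(\zeta)|\le m$. Hence, by \eqref{sob}, for
every site $x$,
\[
\|\sigma_\zeta\|_{-1}^2\le C\big\{\|\zeta\|_{-1}^2+G_n\big\}
\le C\big\{\|\zeta+\delta_x\|_{-1}^2+G_n\big\}\,.
\]
Multiply by $U_\zeta(x)^2/N$, sum over $x$ and use \eqref{add}. This gives
\[
\int\|\sigma_\zeta\|_{-1}^2\,\overline{U_\zeta^2}\,d\hat\pi
\le C\big\{G_n+E_f\|\eta\|_{-1}^2\big\}\,,
\]
and Lemma \ref{ibp}(b) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s7}

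\subsection{Decay of the entropy}

Fix $0<\eps<1/10$ and set $t_*=t_1+\eps NG_n$.

\begin{lemma}\label{small}
Uniformly over the initial configuration, $H(f_{t_*})=o(N)$.
\end{lemma}

\begin{proof}
Let $T(\eta)=N\Phi(\rho)-\sum_xg(\eta_x)$. We claim that there is a
constant $C_2>0$ such that, for every density $f$,
\begin{equation}\label{HT}
H(f)\le C_2\,E_f[T]+CV^6I(f)+CN(\log N)/V\,.
\end{equation}

Start from \eqref{two}. By \eqref{crude}, the blocks with $k_B\le V^2$
contribute at most $CV^6I(f)$. There are at most $m/V^2$ other blocks, and
each of them has at most $(m+1)^{V+1}$ states. Their contribution is thus
at most $CN(\log N)/V$.

Let $\mathfrak s(r)=(1+r)\log(1+r)-r\log r$ and $\rho_B=k_B/|B|$. By
Stirling's formula,
\[
H(f^\star)\le E_f[-\log\pi^\star(k)]
\le E_f\Big[\sum_B|B|\,\{\mathfrak s(\rho)-\mathfrak s(\rho_B)\}\Big]+CM\log N\,.
\]
For all $r\ge0$,
\begin{align*}
\mathfrak s(\rho)+\mathfrak s'(\rho)(r-\rho)-\mathfrak s(r)
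&\le\frac{C_2\,(r-\rho)^2}{(1+\rho)^2(1+r)}\\
&=C_2\,\big\{\Phi(\rho)+\Phi'(\rho)(r-\rho)-\Phi(r)\big\}\,.
\end{align*}
The linear terms vanish when summed over the blocks. Finally, Corollary
\ref{one} replaces $\sum_B|B|\Phi(\rho_B)$ by $\sum_xg(\eta_x)$, with an
error in expectation of at most $CN/V+CV^3I(f)$. This proves \eqref{HT}.

When $u$ is the constant $\rho$, the right-hand side of \eqref{gen} equals
$-2(1+\rho)T$. Hence, by Theorem \ref{t2} and Lemma \ref{melt},
\[
\int_{t_1}^{t_*}E_{f_t}[T]\,dt\le\bb E_\eta\|\eta(t_1)\|_{-1}^2+mG_n=o(N^2G_n)\,.
\]
Integrate \eqref{HT} over $[t_1,t_*]$. Since $H(f_t)$ is nonincreasing and
$V^6=o(NG_n)$, we obtain from \eqref{ent} that
$\eps NG_nH(f_{t_*})=o(N^2G_n)$.
\end{proof}

Let $h_0=\{N(1+H(f_{t_*}))\}^{1/2}$, which is $o(N)$. By Markov's
inequality, the event $\{f_{t_*}\le e^{h_0}\}$ has probability $1-o(1)$
under $f_{t_*}d\pi$. Condition the process on this event at time $t_*$,
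and let $\tilde f_t$, $t\ge t_*$, be the resulting densities. Then
\begin{equation}\label{tilde}
\tilde f_t\le(1+o(1))f_t\,,\qquad\int|\tilde f_t-f_t|\,d\pi=o(1)\,.
\end{equation}
Let $q=1+\eps$ and $R(t)=\eps^{-1}\log\int\tilde f_t^{\,q}\,d\pi$. This
function is nonincreasing, $R(t_*)=o(N)$, and $H(\tilde f_t)\le R(t)$ by
Jensen's inequality.

\begin{proposition}\label{decay}
There is a constant $K_\eps$ such that, for all $t\ge t_*$,
\[
R(t)\le K_\eps+N\exp\big\{-2(1-4\eps)\,\lambda\,(t-t_1-2\eps NG_n)\big\}\,.
\]
\end{proposition}

\begin{proof}
Write $f=\tilde f_t$. The elementary inequality
\[
(s^\eps-r^\eps)(s-r)\ge4\eps q^{-2}(s^{q/2}-r^{q/2})^2\,,\qquad r,s\ge0\,,
\]
gives $R'(t)\le-(4/q)\,I(f^q)/\int f^qd\pi$.

Let $K=2\eps^{-1}\log(1/\eps)$ and $K_\eps=K+2$, and assume that
$R(t)>K_\eps$. Set $h=R(t)-K$ and $w=(f^{q/2}-e^{qh/2})_+$. Then
$\pi[w>0]\le e^{-h}$, $I(w^2)\le I(f^q)$, and
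\[
\int(f^{q/2}-w)^2\,d\pi=\int(f\wedge e^h)^q\,d\pi\le e^{\eps h}=\eps^2\int f^q\,d\pi\,.
\]
Thus $\int w^2d\pi\ge(1-\eps)^2\int f^qd\pi$. Apply Theorem \ref{t3} to
$w^2/\int w^2d\pi$. With $r=R-K_\eps$ and $a=2(1-4\eps)\lambda$, we get
\[
r'\le-\min\{a\,r\,,\,c_0/G_n\}\qquad\text{as long as } r>0\,.
\]
So $a^{-1}\log r+G_nr/c_0$ decreases at rate at least one. At time $t_*$ we
have $r\le N$ and $G_nr/c_0\le\eps NG_n$, and the result follows.
\end{proof}

\subsection{The upper bound}

Morris \cite{mor} proved that, on the complete graph, the zero-range
process with unit rate has spectral gap at least $c(1+\rho)^{-2}$. In our
notation, for every function $F$ on $\Omega_m$,
\[
\operatorname{Var}_\pi(F)\le C\int\frac1{N}\sum_{x,y}
[F(\zeta+\delta_x)-F(\zeta+\delta_y)]^2\,d\hat\pi\,.
\]
By the Poincar\'e inequality for $\Delta$ and \eqref{dir}, the spectral
gap of $L$ is at least $c/n^2$.

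Let $s=t_1+2\eps NG_n+t_2/(1-4\eps)$. By Proposition \ref{decay},
$\int\tilde f_s^{\,q}d\pi\le C_\eps$. Split $\tilde f_s$ according to
whether it exceeds a level $K$. The part above $K$ has $L^1$ norm at most
$C_\eps K^{-\eps}$, and the other part has $L^2$ norm at most $\sqrt K$.
Therefore
\[
\int|\tilde f_{s+\eps t_2}-1|\,d\pi\le2C_\eps K^{-\eps}+\sqrt K\,e^{-c\,\eps t_2/n^2}\,.
\]
Let $n\to\infty$, and then $K\to\infty$. By \eqref{tilde},
$d_n(s+\eps t_2)\to0$. Since $s+\eps t_2\le(1+C\eps)(t_1+t_2)$, the second
limit in Theorem \ref{t1} follows.

\subsection{The lower bound}

Start from $\eta=m\delta_0$, and let $u_t$ be the corresponding solution
of \eqref{pde}.

\smallskip\noindent{\bf Dimension $d\ge3$.}
Let $t=t_1-\eps NG_n$. Since $\|\delta_0\|_1\le1$, Theorem \ref{t2} shows
that $\eta_0(t)-u_t(0)=o(N)$ in probability. By Lemma \ref{pile},
$\eta_0(t)\ge c\,\eps N$ with probability tending to one, whereas
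$E_\pi[\eta_0]=\rho$. Thus $d_n(t)\to1$. This is enough, because
$t_2=o(t_1)$.

\smallskip\noindent{\bf Dimension $d=2$.}
Here $N=n^2$ and $e^{\lambda t_2}=\sqrt N$. We may assume that
$\alpha<1/2$, and we take $\eps$ small in terms of $\alpha$. Let
\[
s_0=t_1+t_2/10\,,\qquad s_1=t_1+(1-\alpha)t_2\,,\qquad
A_t=\tfrac12N^{1-C_1\eps}e^{-\lambda(t-t_1)}\,.
\]
On $[s_0,s_1]$ we have $\frac12N^{(1+\alpha)/2-C_1\eps}\le A_t\le N^{19/20}$.

By Theorem \ref{t2}, $\bb E_\eta\|\eta(t)-u_t\|_{-1}^2\le CN^{15/8}\log n$ on
this interval. Since $\|\psi\|_1\le C$ and $15/16<19/20$, Lemma \ref{mode}
and \eqref{tilde} give
\begin{equation}\label{start}
E_{\tilde f_{s_0}}\big[\mathbf 1\{Y<A_{s_0}\}\big]\to0\,,\qquad
E_{\tilde f_t}\|\eta\|_{-1}^2\le N^{19/10+C\eps}\quad\text{on }[s_0,s_1]\,.
\end{equation}
By \eqref{ent}, applied to $\tilde f_t$, and Proposition \ref{decay},
\begin{equation}\label{tail}
\int_t^\infty I(\tilde f_s)\,ds\le N^{-1+C\eps}A_t^2\quad\text{on }[s_0,s_1]\,.
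\end{equation}

Fix a smooth function $\vartheta:\bb R\to[0,1]$ which equals $1$ on
$(-\infty,1/2]$ and vanishes on $[1,\infty)$. Let
$J(t)=E_{\tilde f_t}[\vartheta(Y/A_t)]$, so that $J(s_0)\to0$. Jumps occur at
total rate at most $N$ and change $Y$ by at most $C/n$. By Taylor's
formula and \eqref{LY},
\[
J'(t)\le-\frac{\gamma_n}{A_t}\,E_{\tilde f_t}\big[\vartheta'(Y/A_t)\,\Xi\big]+\frac C{A_t^2}\,\cdot
\]
Apply Proposition \ref{bg} with $K=C/A_t$, and use \eqref{start}:
\[
J'(t)\le\frac C{NA_t}\Big\{N^{19/20+C\eps}\,I(\tilde f_t)^{1/2}
+NG_n\,I(\tilde f_t)+\frac N{A_t}\Big\}\,.
\]

Divide $[s_0,s_1]$ into $O(\log n)$ intervals of length at most $N$. On each
of them $A_t$ varies by a bounded factor. By \eqref{tail} and the Schwarz
inequality, $J$ increases on such an interval by at most
\[
C\big\{N^{-1/20+C\eps}+N^{-1+C\eps}A_t+NA_t^{-2}\big\}
\le C\big\{N^{-1/20+C\eps}+N^{-\alpha+C\eps}\big\}\,.
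\]
Hence $J(s_1)\to0$. By \eqref{tilde}, $Y(\eta(s_1))\ge A_{s_1}/2$ with
probability tending to one, and $A_{s_1}/\sqrt N\to\infty$.

Under $\pi$, the variables $\eta_x$ are exchangeable, and
$\pi[\eta_x\ge j]\le\{m/(N+m-1)\}^j$. Since $\psi$ has sum zero,
$E_\pi[Y^2]\le CN$. Therefore $d_n(s_1)\to1$. As
$s_1\ge(1-\alpha)(t_1+t_2)$, the proof of Theorem \ref{t1} is complete.
\qed

\section{Random walk estimates}\label{s8}

\begin{lemma}\label{green}
On the torus, $G_n\sim(2/\pi)\log n$ if $d=2$, and $G_n\to\mc G(0)$ if
$d\ge3$. On the cube, $G_n\sim(8/\pi)\log n$ if $d=2$, and
$G_n\to\sum_{z\in\{0,1\}^d}\mc G(z)$ if $d\ge3$. In all cases,
$G(x,x)\le G_n$ for every $x$, and
\[
-\frac{Cn^2}N\le G(0,x)\le G_n-\frac12\quad(x\ne0)\,,\qquad
\sum_xG(0,x)^2\le Cn^2\,.
\]
\end{lemma}

\begin{proof}
On the torus, the eigenvalues of $-\Delta$ are
$\gamma(k)=d^{-1}\sum_j[1-\cos(2\pi k_j/n)]$, and
$\gamma(k)\ge c|k|^2/n^2$ for $|k_j|\le n/2$. Moreover,
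\[
G(0,x)=\frac1N\sum_{k\ne0}\frac{e^{2\pi ik\cdot x/n}}{\gamma(k)}
=\int_0^\infty\Big[p_t(0,x)-\frac1N\Big]\,dt\,,
\]
where $p_t$ is the heat kernel. The first formula gives the classical
asymptotics of $G(0,x)$ for fixed $x$. By Parseval's identity it also
gives the bound on the sum of squares. In the second formula, the
integral over $[0,n^2]$ is at least $-n^2/N$. The rest is at most
$N^{-1}\sum_{k\ne0}e^{-n^2\gamma(k)}/\gamma(k)\le Cn^2/N$ in absolute value.

On the cube, the method of images gives
$G(x,y)=\sum_JG^{(2n)}(x,R_Jy)$. Here $G^{(2n)}$ is the Green function of
the torus of side $2n$, the sum is over $J\subset\{1,\dots,d\}$, and $R_J$
replaces $y_j$ by $-1-y_j$ for $j\in J$. The previous estimates therefore
carry over. The heat kernel of a cycle is nonincreasing in the distance,
so $G^{(2n)}(x,R_Jx)$ is largest at $x=0$. Hence $G(x,x)\le G_n$.

Finally, in both cases the spectrum of $-\Delta$ lies in $[0,2]$. For
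$x\ne0$ this gives $1\le\|\delta_0-\delta_x\|_{-1}^2\le2[G_n-G(0,x)]$.
\end{proof}

\begin{lemma}\label{walk}
For every function $U$ on $\Lambda_n$,
\[
\sum_x\Psi\big(U(x)^2,\overline{U^2}\,\big)\le\Big(1+\frac Cn\Big)\frac2{\gamma_n}\,\|U\|_1^2\,.
\]
\end{lemma}

\begin{proof}
Chen and Sheu \cite{cs} proved that, on a cycle of even length, the
logarithmic Sobolev constant of the simple random walk is half its
spectral gap. This is the stated inequality, with $C=0$, for even cycles.
On an odd cycle, duplicate one vertex. The Dirichlet sum is unchanged,
and $\inf_s\sum_x\Psi(U(x)^2,s)$ does not decrease. Tensorization gives the
result on the torus. For the cube, extend $U$ by reflection to the torus
of side $2n$.
\end{proof}

\section{Entropy factorization}\label{s9}

We use the following known result. Let $\mu$ be a probability measure
which charges all the $r$-element subsets of a finite set. Assume that,
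for every set $T$ with $r-2$ elements, the matrix
$(\mu(T\cup\{i,i'\}))_{i,i'\notin T}$, with zeros on the diagonal, has at
most one positive eigenvalue. Then $\mu$ is strongly log-concave
\cite{bh}. For such measures, Cryan, Guo and Mousa \cite{cgm} proved that
the deletion of a uniformly chosen element contracts the relative entropy
with respect to $\mu$ by the factor $1-1/r$. By the chain rule, this means
that for every $f\ge0$,
\begin{equation}\label{cgm}
\Ent_\mu(f)\le\sum_{|T|=r-1}\ \inf_{s>0}\ \sum_{i\notin T}
\mu(T\cup\{i\})\,\Psi\big(f(T\cup\{i\}),s\big)\,.
\end{equation}

\begin{lemma}\label{fact}
Let $b_1,\dots,b_M$ be positive log-concave sequences on
$\{0,1,2,\dots\}$, and let $r\ge2$. Let $P$ be the probability measure
proportional to $\prod_Bb_B(j_B)/j_B!$ on the nonnegative integer vectors
$j$ of sum $r$. For every $f\ge0$,
\[
\Ent_P(f)\le\sum_\kappa\ \inf_{s>0}\ \sum_{B=1}^M(\kappa_B+1)\,P(\kappa+e_B)\,
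\Psi\big(f(\kappa+e_B),s\big)\,,
\]
where $\kappa$ runs over the nonnegative integer vectors of sum $r-1$.
\end{lemma}

\begin{proof}
Take $M$ disjoint groups of $\ell\ge r$ points. Give each $r$-element subset
a weight proportional to $\prod_Bb_B(j_B)$, where $j_B$ is the number of
its points in the group $B$.

Let $T$ have $r-2$ elements and counts $j$. Multiply the rows and the
columns of the associated matrix by suitable positive numbers, the same
for the row and the column of a given index. It becomes
\[
\mathbf 1\mathbf 1^{\dagger}-\sum_B(1-\tau_B)\,\mathbf 1_B\mathbf 1_B^{\dagger}
-\sum_B\tau_B\operatorname{diag}(\mathbf 1_B)\,,\qquad
\tau_B=\frac{b_B(j_B)\,b_B(j_B+2)}{b_B(j_B+1)^2}\,\cdot
\]
By log-concavity, $0<\tau_B\le1$. This is a matrix of rank one minus a
positive semidefinite matrix, so it has at most one positive eigenvalue.

Apply \eqref{cgm} to a function of the counts, using the same $s$ for all
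the sets $T$ with the same counts. We obtain the stated inequality, with
$P$ replaced by the law of the counts. This law is proportional to
$\prod_B\binom\ell{j_B}b_B(j_B)$, and it converges to $P$ as
$\ell\to\infty$.
\end{proof}

\end{document}
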